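\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,fullpage,enumitem}

\newcommand{\BS}{\mathcal{B}\Sigma}
\newcommand{\lq}{}
\renewcommand{\lq}[2]{\lesssim_{#1}^{#2}}
\newcommand{\eqv}[2]{\cong_{#1}^{#2}}
\newcommand{\tow}{\operatorname{tow}}
\newcommand{\Tower}{\textsc{Tower}}
\newcommand{\Ff}{\mathbf{F}_4}
\newcommand{\As}{\mathcal{A}}
\newcommand{\Gs}{\mathcal{G}}
\newcommand{\Js}{\mathcal{J}}
\newcommand{\Tg}{\mathsf{T}}
\newcommand{\lk}{\mathord{\diamond}}
\newcommand{\dn}{\mathord{\downarrow}}
\newcommand{\up}{\mathord{\uparrow}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\title{The Complexity of Quantifier Alternation over Words}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

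\begin{abstract}
We study the cost of locating a regular language in the quantifier alternation
hierarchy of first-order logic. Work on this hierarchy has concentrated on
decidability, and complexity bounds were known for its first levels only.

We prove that a fixed level is already non-elementary: separation for
$\Sigma_5$ and membership for $\Sigma_6$ and $\BS_6$ are \Tower-hard, over
finite and over infinite words. Over finite words, we then show that deciding
$\Sigma_n$ takes a time given by the tower function \emph{iterated}
$\Theta(n)$ times. When $n$ is part of the input, $\Sigma_n$-separation and
$\Sigma_n$-membership are therefore complete for the fast-growing class $\Ff$.
The lower bounds also apply to the dot-depth problem.
\end{abstract}

\maketitle

\section{Introduction}

A regular language is usually handed to us as an automaton, which says little
about how simply it can be described in logic. For a fixed logic, the
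\emph{membership problem} asks whether a given regular language has a
description in that logic. The model result concerns first-order logic (FO). By
the theorems of Sch\"utzenberger~\cite{schutz} and of McNaughton and
Papert~\cite{mp}, it suffices to test whether the syntactic monoid is aperiodic.

Once a language is known to be first-order definable, one wants to know how
many blocks of quantifiers it requires. This leads to the classes $\Sigma_n$
($n$ blocks, the first one existential) and to their Boolean closures $\BS_n$.
They form a strict hierarchy~\cite{bk}. With the successor relation added, it
is the dot-depth hierarchy of Cohen and Brzozowski~\cite{cb,thomas}.

Progress was made one level at a time. Membership was solved for $\BS_1$ by
Simon~\cite{simon75}, and for $\Sigma_2$ by Arfi~\cite{arfi} and by Pin and
Weil~\cite{pw}. The next levels were reached through \emph{separation}, which
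asks whether the logic can tell two regular languages apart. Place and Zeitoun
decided $\Sigma_2$-separation and membership for $\BS_2$ and
$\Sigma_3$~\cite{pzqalt}. Place decided $\Sigma_3$-separation and
$\Sigma_4$-membership~\cite{place}. Pierron, Place and Zeitoun~\cite{ppz}
carried most of these results to infinite words. Later came
$\BS_2$-separation~\cite{pzdd2} and $\BS_3$-membership~\cite{pzdd3}. A recent
preprint~\cite{all} announces decidability at every level.

Much less is known about the cost of these problems, and what is known is
moderate. Separation for $\Sigma_2$ is \textsc{PSpace}-complete~\cite{pzcomp},
and separation for the whole of FO is in \textsc{ExpTime}~\cite{pzfo,pzcomp}.
Gla{\ss}er, Schmitz and Selivanov~\cite{gss} raised the possibility that
membership, for deterministic automata, is in \textsc{NL} at every level.
Stockmeyer's non-elementary bound for satisfiability~\cite{stock} does not
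apply: there the input is a formula, and its alternation is unbounded.

We show that the intermediate levels are far harder than both the low levels
and full FO. There is no elementary algorithm for $\Sigma_5$-separation, for
$\Sigma_6$-membership, or for dot-depth six. Moreover, every four further
levels cost one more application of the \emph{tower function}. We match this
with an algorithm for $\Sigma_n$-separation that uses two applications of the
tower function per level. Deciding how many quantifier blocks a language needs
is thus primitive recursive, and complete for the class that follows \Tower{}
in Schmitz's hierarchy~\cite{schmitz}.

We claim no priority for decidability. We use nothing from~\cite{all}, of which
we have seen only excerpts. Our upper bound concerns the levels $\Sigma_n$ over
finite words. For the levels $\BS_n$, and for infinite words, we prove lower
bounds only. Section~\ref{sec:problem} states the results and ends with an
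outline.

\section{Presentation of the Problem}\label{sec:problem}

\subsection{The Quantifier Alternation Hierarchy}

A word over a finite alphabet $A$ is seen as a set of positions with the order
$<$ and a predicate $P_a$ for each $a\in A$. A sentence is $\Sigma_n$ if it has
a prenex form with $n$ blocks of quantifiers, possibly empty, of which the
first is existential. It is $\BS_n$ if it is a Boolean combination of
$\Sigma_n$ sentences. We use the same names for the classes of languages that
these sentences define, so that $\Sigma_n\subseteq\BS_n\subseteq\Sigma_{n+1}$.
Words are finite unless stated otherwise. We allow the empty word, which makes
no difference to the results.

\subsection{Decision Problems}

Let $\mathcal F$ be a level. We say that $L_1$ is \emph{$\mathcal F$-separable}
from $L_2$ if some $K\in\mathcal F$ contains $L_1$ and is disjoint from $L_2$.
The \emph{separation problem} asks this of two nondeterministic automata (NFAs).
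The \emph{membership problem} asks whether the language of a deterministic
automaton is in $\mathcal F$, that is, separable from its complement. At the
complexities considered here, one could equally use monoids or regular
expressions as inputs.

\smallskip\noindent{\bf Complexity Classes.}
Let $\tow(0)=1$ and $\tow(h+1)=2^{\tow(h)}$, and write $\tow^{(t)}$ for the
$t$-fold iterate of $\tow$. The class \Tower{} consists of the problems
decidable in time $\tow(f(s))$ on inputs of size $s$, with $f$ elementary. The
class $\Ff$ consists of those decidable in time $\tow^{(f(s))}(s)$, with $f$ a
fixed iterate of $\tow$. Hardness for each class refers to reductions running
within such a time $f$; see~\cite{schmitz}. Both classes are closed under
complement.

Given a Turing machine $M$ and integers $t,h$ in unary, let
$\mathrm{Acc}(t,M,h)$ be the statement that $M$ accepts the empty input within
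$\tow^{(t)}(h)$ steps. By padding, deciding it is $\Ff$-complete, and it is
\Tower-complete for $t=1$.

\begin{theorem}\label{thm:main}
The following hold over finite words.
\begin{enumerate}[label=$\alph*)$]
\item For every $n\ge5$, $\Sigma_n$-separation, $\Sigma_{n+1}$-membership and
$\BS_{n+1}$-membership are \Tower-hard.
\item From $(t,M,h)$ one can compute in elementary time instances of
$\Sigma_{4t+2}$-separation, of $\Sigma_{4t+3}$-membership and of
$\BS_{4t+3}$-membership that are negative exactly when $\mathrm{Acc}(t,M,h)$
holds.
\item One algorithm decides $\Sigma_n$-separation for all $n\geq1$, in time
$\tow^{(2n)}(s+O(1))$ on automata of size $s$.
\end{enumerate}
Items $a)$ and $b)$ also hold over infinite words. Their statements on
membership also hold for the corresponding levels of the dot-depth hierarchy.
\end{theorem}

\begin{corollary}
When $n$ is part of the input, $\Sigma_n$-separation and $\Sigma_n$-membership
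are $\Ff$-complete, and deciding whether a regular language has dot-depth at
most $n$ is $\Ff$-hard.
\end{corollary}

Section~\ref{sec:prelim} introduces alphabets in which a letter is visible only
from some level on. Section~\ref{sec:forks} contains the main construction: it
makes an automaton exponentially smaller \emph{without raising the level}, and
so it can be repeated at will. We deduce the lower bounds for separation in
Section~\ref{sec:sep} and for membership in Section~\ref{sec:memb}. The
algorithm is in Section~\ref{sec:algo}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Stratified Alphabets and Logical Preorders}

A \emph{stratified alphabet} is a finite set $A$ in which each letter $a$ has a
\emph{level} $\lambda(a)\ge1$. We write $A_{\le k}$ for the set of letters of
level at most $k$. The alphabet is \emph{flat} if all levels are $1$.

The $\Sigma_0$ formulas are the Boolean combinations of atoms $x<y$ and $x=y$.
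For $k\ge1$, the $\Sigma_k$ formulas are built from negations of $\Sigma_{k-1}$
formulas using $\wedge$, $\vee$ and the quantifications
$\exists x\,(P_a(x)\wedge\cdots)$ with $a\in A_{\le k}$. Over a flat alphabet
these formulas define the usual classes.

We define relations $\lq kr$ on $A^*$, and call $r$ the \emph{rank}. If $k=0$
or $r=0$, all words are related. Otherwise, $u\lq kr v$ when
\begin{enumerate}[label=(\roman*)]
\item $v\lq{k-1}r u$, and
\item for each factorization $u=u_1au_2$ with $a\in A_{\le k}$, there is a
factorization $v=v_1av_2$ with $u_1\lq k{r-1}v_1$ and $u_2\lq k{r-1}v_2$.
\end{enumerate}
We call an application of (ii) a \emph{cut}, and write $\eqv kr$ for the
equivalence associated with $\lq kr$.

\begin{fact}\label{fct:basic}
Let $k,r\ge1$.
\begin{enumerate}
\item The relation $\lq kr$ is a preorder of finite index, compatible with
concatenation. It gets finer as $k$ or $r$ grows, and it is contained in
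$\eqv{k-1}r$.
\item If $u\lq kr v$, the letters of level at most $k$ that occur in $u$ occur
in $v$, and the letters of level less than $k$ that occur in $v$ occur in $u$.
\item If $v$ is obtained from $u$ by inserting letters of level at least $k$,
then $u\lq kr v$. If their levels exceed $k$, then $u\eqv kr v$.
\item Erasing all occurrences of some letters preserves $\lq kr$.
\item If $A$ is flat and $u_1u_2\lq k{r+1}v$, then $v=v_1v_2$ with
$u_i\lq kr v_i$.
\item A language is in $\Sigma_k$ if and only if it is upward closed for
$\lq k\rho$ for some $\rho$.
\end{enumerate}
\end{fact}

\begin{proof}
Items (1) to (4) are direct inductions. For (5), cut at the last letter of
$u_1$, if there is one.

For (6), take words $u_0a_1u_1\cdots a_ju_j$ and $v_0a_1v_1\cdots a_jv_j$ with
$u_i\lq kr v_i$, and place the free variables on the letters $a_i$. By
structural induction, a $\Sigma_k$ formula of quantifier rank at most $r$ that
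holds in the first word holds in the second: use (i) for negations and (ii) for
quantifiers. Conversely, for each word $u$, there is a $\Sigma_k$ formula
saying that $u\lq kr v$, where $v$ is the factor between two given positions or
ends of the word. Condition (ii) is a conjunction of existential statements.
Condition (i) says that $u'\lq{k-1}r v$ fails for each of the finitely many
classes of words $u'$ for which $u'\lq{k-1}r u$ fails.
\end{proof}

By (6), $L_1$ is \emph{not} $\Sigma_k$-separable from $L_2$ if and only if for
every $r$ there are $u\in L_1$ and $v\in L_2$ with $u\lq kr v$. The same holds
for $\BS_k$ and $\eqv kr$. We use this criterion and Fact~\ref{fct:basic}
freely. The next lemma is classical for flat alphabets (see~\cite{pzqalt}).

\begin{lemma}[Pumping Lemma]\label{lem:pump}
Let $k\geq 1$ and $N,N',N''\ge2^r$. Then $u^N\eqv kr u^{N'}$. If moreover
$z\lq{k-1}r u$, then $u^N\lq kr u^{N'}zu^{N''}$.
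\end{lemma}

\begin{proof}
The first statement holds already for $N,N'\ge2^r-1$, by induction: answer a
cut so that the numbers of full copies of $u$ on each side agree up to the
threshold $2^{r-1}-1$.

For the second, (i) follows from the first statement. For (ii), consider a cut
with $i$ full copies of $u$ on its left and $j$ on its right. By symmetry,
assume $j\ge2^{r-1}$. Answer in $u^{N'}$, with $\min(i,2^{r-1}-1)$ copies on
the left. At least $2^{r-1}$ copies remain before $z$, so induction on $r$
applies on the right.
\end{proof}

For $D\subseteq A$, write a word as $x_0d_1x_1\cdots d_jx_j$, where the $d_i$
are in $D$ and the $x_i$ contain no letter of $D$. The $x_i$ are its
\emph{$D$-pieces}.

\begin{lemma}[Piece Lemma]\label{lem:piece}
Let $r\geq1$, $D\subseteq A_{\le k-1}$ and $u\lq k{r+2}v$. For every $D$-piece
$x$ of $u$ there is a $D$-piece $x'$ of $v$ with $x\lq kr x'$.
\end{lemma}

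\begin{proof}
Cut at the at most two letters that delimit $x$. The factor matched with $x$
has no letter of $D$, by Fact~\ref{fct:basic}(2).
\end{proof}

\subsection{Removing the Levels}

Stratified alphabets can be simulated by flat ones without changing the level
of the logic. We first need a way to substitute words for letters.

\begin{lemma}[Padding Lemma]\label{lem:pad}
Let $A,B$ be stratified alphabets, $f\in B^*$, $N>2^{r+1}$ and $e=f^N$. Let
$\gamma:A\to B^*$ satisfy $e\gamma(a)e\eqv{\lambda(a)-1}r e$ for all $a$, and set
\[\theta(a_1\cdots a_j)=e\gamma(a_1)e\cdots\gamma(a_j)e.\]
Then, for every $k$, $u\lq kr v$ implies $\theta(u)\lq kr\theta(v)$.
\end{lemma}

\begin{proof}
We prove this for all ranks $\rho\le r$, by induction on $k+\rho$. Erasing the
letters of level above $k$ does not change the $\eqv kr$-classes of $u$, $v$,
$\theta(u)$ and $\theta(v)$, so assume there are none. Condition (i) holds by
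induction. A cut inside a factor $\gamma(a)$ determines a factorization
$u=u_1au_2$. Take the matching $v=v_1av_2$ and answer at the same place of
$\gamma(a)$. Induction gives $\theta(u_i)\lq k{\rho-1}\theta(v_i)$, which
suffices.

A cut inside a copy of $e$ leaves at least $2^r$ copies of $f$ on one side
within that copy, say on the right. Suppose that this copy follows $\gamma(a)$.
Match $a$ as before, and answer at the same place of the following copy of $e$.
The left parts are $\theta(u_1)x$ and $\theta(v_1)x$ for a common word $x$. By
pumping, the right parts are equivalent to $y\theta(u_2)$ and $y\theta(v_2)$
for a common word $y$. If the copy of $e$ is the first one, answer in the first
copy, and argue in the same way with $u_2=u$ and $v_2=v$.
\end{proof}

Let $H=\{h_1,\dots,h_m\}\subseteq A$ consist of letters of the same level
$\ell\ge2$. Form an alphabet $B$ by replacing $H$ with three new letters:
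$\dagger$ of level $1$, and $0,1$ of level $\ell-1$. The \emph{decoding}
$\delta:B^*\to A^*$ scans a word, copies the old letters and drops the new
ones. In addition, at each $\dagger$ but the first, it looks at the factor
since the previous $\dagger$. If this factor has no $0$ and exactly $i$ letters
$1$, it outputs $h_{\min(i+1,m)}$.

\begin{lemma}[Coding Lemma]\label{lem:code}
Let $r\geq1$.
\begin{enumerate}
\item For each $k$ there is $r'$ such that $u\lq k{r'}v$ implies
$\delta(u)\lq kr\delta(v)$.
\item There is $\theta:A^*\to B^*$ such that $\delta\circ\theta$ is the identity
and, for all $k$, $u\lq kr v$ implies $\theta(u)\lq kr\theta(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The property ``$h_i$ is output at position $x$'' is $\Sigma_\ell$: guess the
previous $\dagger$, and check a Boolean combination of $\Sigma_{\ell-1}$
conditions. Substituting it for $P_{h_i}(x)$ shows that $\delta^{-1}$ preserves
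$\Sigma_k$. Applied to the finitely many upward closed sets of $\lq kr$, this
gives (1).

For (2), use Lemma~\ref{lem:pad} with $f={\dagger}01^m$, with
$\gamma(h_i)={\dagger}1^{i-1}$, and with $\gamma(a)=a$ for the other letters.
Since $\gamma(h_i)\lq{\ell-1}r f$, pumping gives $e\lq\ell r e\gamma(h_i)e$,
which implies the hypothesis for $h_i$. For the other letters,
$eae\eqv{\lambda(a)-1}r ee\eqv{\lambda(a)-1}r e$.
\end{proof}

Thus taking inverse images under $\delta$ changes neither $\Sigma_k$- nor
$\BS_k$-separability. We obtain two operations on instances.

\smallskip\noindent{\bf Flattening.}
Let $\ell$ be the highest level. Code all letters of level $\ell$, then all
letters of level $\ell-1$, and so on. This yields an equivalent instance over a
flat alphabet, in exponential time. The new alphabet consists of $A_{\le1}$ and
at most $\ell+1$ other letters.

\smallskip\noindent{\bf Shifting.}
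Adding $1$ to every level turns $\lq kr$ into $\lq{k+1}r$, because $\lq1r$
becomes trivial. Shifting before flattening therefore costs one level, and
leaves at most $\ell+2$ letters.

\section{Forks and Their Compression}\label{sec:forks}

Fix $k\ge3$. A \emph{fork} is a triple $(P,P',L)$ of regular languages over a
stratified alphabet $A$ with levels at most $k+1$, such that
$L\subseteq(A_{\le k})^*$. A \emph{solution of rank $r$} is a triple
$(p,p',w)\in P\times P'\times L$ with
\[p\lq{k+2}r p'\qquad\text{and}\qquad p\lq kr w.\]
The fork is \emph{solvable} if it has solutions of every rank. In our
applications, $P$ and $P'$ have small automata and $L$ has a huge one.

\subsection{Forks and Separation for $\Sigma_{k+2}$}

The second inequality can be absorbed into the first. Let $(P,P',Z)$ be a fork.
Add new letters $\#$ and $\$$ of level $1$, and $\Tg$ of level $k+1$. We call a
word over this larger alphabet a \emph{group}. Its $\{\$\}$-pieces are its
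\emph{blocks}, and its $\{\#,\$\}$-pieces are its \emph{items}. An item is
\emph{tagged} if it contains $\Tg$. We define two languages, both with NFAs of
polynomial size.
\begin{itemize}
\item[--] $G$ consists of the groups whose items all lie in $\Tg Z\cup P$, and
in which every block has both a tagged and an untagged item.
\item[--] $G'$ consists of the groups whose untagged items all lie in $P'$, and
in which some block has only tagged items.
\end{itemize}

\begin{lemma}\label{lem:cert}
Let $r\ge1$.
\begin{enumerate}
\item If $(p,p',z)$ is a solution of rank $r$, there are $g\in G$, $g'\in G'$
and a group $\bar g$ whose items all equal $z$, such that $g\lq{k+2}r g'$ and
$g\lq kr\bar g$.
\item If $g\in G$, $g'\in G'$ and $g\lq{k+2}{r+4}g'$, there is a solution
$(p,p',z)$ of rank $r$ such that $\Tg z$ is an item of $g$.
\end{enumerate}
In particular, the fork is solvable if and only if $G$ is not
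$\Sigma_{k+2}$-separable from $G'$.
\end{lemma}

\begin{proof}
For (1), let $N=2^r$ and
\[x=(\Tg z\#)^N\Tg z,\qquad b=(\Tg z\#)^N\,p\#\,(\Tg z\#)^N\Tg z.\]
Let $b'$ be $b$ with $p'$ in place of $p$. Since $p\#\lq kr\Tg z\#$, pumping
gives $x\lq{k+1}r b$. Pumping again, and using $b\lq{k+2}r b'$, we get
\[g:=(b\$)^Nb\ \lq{k+2}r\ (b'\$)^N\,x\$\,(b'\$)^Nb'=:g'.\]
To obtain $\bar g$, replace every item of $g$ by $z$.

For (2), we use the Piece Lemma four times. Let $x$ be a block of $g'$ with
only tagged items. As $g'\lq{k+1}{r+4}g$, some block $b$ of $g$ satisfies
$x\lq{k+1}{r+2}b$. Let $p\in P$ be an untagged item of $b$. As $b\lq k{r+2}x$,
some item $y$ of $x$ satisfies $p\lq kr y$. In turn, $y\lq{k+1}r y'$ for an
item $y'$ of $b$. Since $y$ is tagged, so is $y'$. Hence $y'=\Tg z$ with
$z\in Z$, and $p\lq kr z$. Finally, $p\lq{k+2}r p'$ for an item $p'$ of $g'$.
This item is untagged by Fact~\ref{fct:basic}(2), so $p'\in P'$.
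\end{proof}

\subsection{The Compression Step}

A \emph{tape automaton} $\As$ is a nondeterministic Turing machine with a
one-way input and a work tape whose two end cells are marked and cannot be
crossed. Its description does not depend on the length of the work tape. We
write $L_m(\As)$ for the regular language that it accepts with $m$ cells.

\begin{proposition}\label{prop:compress}
From NFAs for $P,P'$ and a tape automaton $\As$ over $A_{\le k}$, one can
compute in polynomial time NFAs for languages $P_*,P'_*$ and a tape automaton
$\As_*$, over a larger alphabet, such that for all $j\ge1$,
\[(P,P',L_{2^j}(\As))\text{ is solvable}\iff
(P_*,P'_*,L_j(\As_*))\text{ is solvable}.\]
Both forks have the same parameter $k$.
\end{proposition}

Set $m=2^j$. We write out the runs of $\As$ and split their verification into
$m$ small tests, one per tape cell, as in Kozen's reduction~\cite{kozen}. A
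small automaton can apply only one test to each group. However, we shall force
a single group of the lower word to lie below groups that pass each of the
tests. Nested repetitions also drive the \textsc{PSpace} lower bound
of~\cite{pzcomp}.

\smallskip\noindent{\bf Histories.}
Add to $\As$ idle transitions, which read nothing and change nothing. Let
$\Delta$ consist of its tape symbols and its transitions, and let $\circ$ be a
further symbol. All of these are new letters of level $k$. A \emph{row} is a
word of $\Delta^m(A_{\le k}\cup\{\circ\})$. A step of $\As$ is represented by
the row that lists the tape, with the transition being taken in place of the
scanned symbol, and then the input letter read, or $\circ$ if there is none. A
\emph{history} is the sequence of rows of an accepting run that ends with an
idle step.

For $1\le c\le m$, call a word \emph{$c$-consistent} if it is a nonempty
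sequence of rows such that:
\begin{itemize}
\item[--] entry $c$ of the first row agrees with the initial configuration;
\item[--] entry $c$ of every other row is allowed by entries $c-1,c,c+1$ of the
row before;
\item[--] if entry $c$ of a row is a transition, the row ends with what it
reads; in the last row, such a transition is idle and its state is accepting.
\end{itemize}
A word is a history if and only if it is $c$-consistent for all $c$. Moreover,
once end markers are added, $c$-consistency is defined by forbidding factors of
length at most $2m+4$.

Add a letter $\Box$ of level $1$. Let $Z$ be the set of nonempty words
$\Box a_1\cdots\Box a_i$ with $a_1,\dots,a_i\in A_{\le k}\cup\Delta\cup\{\circ\}$.
We call $a_1\cdots a_i$ the \emph{content} of such a word. Let $Z_c$ be the set
of words of $Z$ with $c$-consistent content, and let $Z_0=Z$. Let $\eta$ be the
morphism that erases $\Box$, $\circ$ and $\Delta$. From now on, $G$ and $G'$
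are the languages associated with the fork $(\eta^{-1}(P),\eta^{-1}(P'),Z)$.
They do not depend on $m$.

\smallskip\noindent{\bf The New Fork.}
Add a set $H=\{h_1,\dots,h_m\}$ of letters of level $2$, and a letter $\lk$ of
level $k-1$. Let $H_c=\{h_1,\dots,h_c\}$, and let $R_c$ be the set of groups
whose items all lie in $Z_c$. Set $V_0=R_0$ and, for $1\le c\le m$,
\begin{align*}
U&=G\,(\lk HG)^*, & W_c&=R_c\,(\lk H_cR_c)^*,\\
U'&=G'\,(\lk HG')^*, & V_c&=(V_{c-1}\lk h_c)^*\,V_{c-1}\,h_c\,W_c .
\end{align*}
Note that in a word of $V_c$, exactly one $h_c$ is not preceded by $\lk$. We
prove below that
\begin{equation}\label{eq:fork}
(P,P',L_m(\As))\text{ is solvable}\iff(U,U',V_m)\text{ is solvable}.
\end{equation}

Let us first deduce the proposition. Apply the Coding Lemma to $H$. Taking
inverse images under $\delta$ preserves solvability in both directions. The
languages $U$ and $U'$ treat all letters of $H$ alike. Hence
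$P_*=\delta^{-1}(U)$ and $P'_*=\delta^{-1}(U')$ have NFAs of polynomial size
that do not depend on $m$.

To recognize $V_m$, keep an integer $c$, initially $0$, and check that each
group is in $R_c$. Between two groups, allow three kinds of separators:
\begin{itemize}
\item[--] $\lk h_i$ with $i\le c$, which leaves $c$ unchanged;
\item[--] $\lk h_{c+1}$, which resets $c$ to $0$;
\item[--] $h_{c+1}$ alone, which increments $c$.
\end{itemize}
By induction, $V_c$ is the set of words that lead to the value $c$, end with a
group, and use no letter of $H\setminus H_c$. So we accept when $c=m$. This
procedure, the test for $R_c$ and the decoding $\delta$ need a finite control
of polynomial size and a fixed number of counters bounded by $m+1$. The
counters fit on separate tracks of $j$ cells, with overflow bits in the
control. This gives $\As_*$, with $L_j(\As_*)=\delta^{-1}(V_m)$.

It remains to prove~\eqref{eq:fork}. We begin with the easier direction.

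\subsection{From Left to Right in~\eqref{eq:fork}}

Let $(p,p',w)$ be a solution of rank $r$. Take a large multiple $N$ of $m+1$,
and let $\theta(a_1\cdots a_i)=\Box^Na_1\Box^N\cdots a_i\Box^N$. The Padding
Lemma applies to $\theta$. Thanks to idle steps, $w$ has a history of length
$(|w|+1)N$ in which its letters occupy the positions $N,2N,\dots,|w|N$. Let
$z\in Z$ have this history as its content. It is obtained from $\theta(w)$ by
inserting letters of level $k$. Hence $(\theta(p),\theta(p'),z)$ is a solution
of rank $r$ of $(\eta^{-1}(P),\eta^{-1}(P'),Z)$.

Lemma~\ref{lem:cert}(1) provides groups $g,g',\bar g$, and $\bar g$ belongs to
every $R_c$. For a group $x$, define
\[y_0(x)=x,\qquad y_c(x)=\big(y_{c-1}(x)\lk h_c\big)^N\,y_{c-1}(x).\]
Then $y_m(g)\in U$, $y_m(g')\in U'$, $y_m(g)\lq{k+2}r y_m(g')$ and
$y_m(g)\lq kr y_m(\bar g)$. Write $y_c$ for $y_c(\bar g)$. It suffices to find,
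by induction, $v_c\in V_c$ with $y_c\lq kr v_c$. Take $v_0=\bar g$. Since $\lk$
has level $k-1$, we have $y_{c-1}h_c\lq{k-1}r y_{c-1}\lk h_c$. By pumping,
\[y_c\ \lq kr\ (y_{c-1}\lk h_c)^N\,y_{c-1}h_c\,y_c\ \lq kr\
(v_{c-1}\lk h_c)^N\,v_{c-1}h_c\,y_c .\]
The last word is in $V_c$, because $y_c\in W_c$.\qed

\subsection{From Right to Left in~\eqref{eq:fork}}

We need two lemmas. The first finds one factor lying below two different words.
The second shows that consistency passes from an upper word to a lower one.

\begin{lemma}\label{lem:junction}
Let $r,c\ge1$, $y\in U$, $v\in V_c$ and $y\lq k{r+6}v$. Then $y$ has a factor
$y'\in U$, made of consecutive groups of $y$, such that $y'\lq kr v'$ for some
$v'\in V_{c-1}$ and $y'\lq kr w'$ for some $w'\in W_c$.
\end{lemma}

\begin{proof}
Write $y=x_0\lk h_cx_1\cdots\lk h_cx_d$, where no $x_i$ contains $h_c$. Here
$d\ge1$, since $v$ contains $h_c$, whose level is less than $k$. Split $v$ in
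the same way, at its factors $\lk h_c$ and at its one bare $h_c$. The
\emph{left parts}, before the bare $h_c$, are in $V_{c-1}$. The \emph{right
parts}, after it, are in $W_c$.

Fix $1\leq i\leq d$, and cut $y$ at the at most six letters of the separators
adjacent to $x_{i-1}$ or $x_i$. The two letters of a separator $\lk h_c$ are
matched with letters of $v$ that have no letter of $H$ between them. In $v$,
each $\lk$ is immediately followed by a letter of $H$, so these two letters are
adjacent. The factors matched with $x_{i-1}$ and $x_i$ contain no $h_c$.
Therefore they are consecutive parts of $v$, separated by $\lk h_c$. So they
are both left parts or both right parts.

Choose one such matching for each $i$. For $i=1$ it involves the first part of
$v$, so it uses left parts. For $i=d$ it involves the last part, so it uses
right parts. Take $i$ such that matching $i$ uses left parts and matching $i+1$
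uses right parts. Then $y'=x_i$ is as required.
\end{proof}

\begin{lemma}\label{lem:inherit}
If $z\in Z$, $z'\in Z_c$ and $z\lq k{2m+6}z'$, then $z\in Z_c$.
\end{lemma}

\begin{proof}
Take a factor of length at most $2m+4$ of the content of $z$, with end markers
added. Cut $z$ at the at most $2m+5$ letters $\Box$ adjacent to the symbols of
this factor. Each content letter $a$ is matched with a factor of $z'$ that
contains $a$ and no $\Box$, hence with $a$ itself. An empty prefix is matched
with a prefix without $\Box$, which is empty. So the same factor occurs in the
end-marked content of $z'$, and it is not forbidden.
\end{proof}

Now let $r\ge2m+6$, and let $(y_m,y',v_m)$ be a solution of $(U,U',V_m)$ of
rank $r+6m+4$. Apply Lemma~\ref{lem:junction} for $c=m,\dots,1$. We get words
$y_{m-1},\dots,y_0$, each made of consecutive groups of the previous one, and
words $v_0\in V_0$ and $w_c\in W_c$, such that
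\[y_0\lq k{r+4}v_0\qquad\text{and}\qquad
y_{c-1}\lq k{r+4}w_c\quad(1\le c\le m).\]
Since $v_0$ has no letter of $H$, the word $y_0$ is a single group $g\in G$.

Apply the Piece Lemma to $y_m$ and $y'$, with $D=H\cup\{\lk\}$. We get a piece
$g'$ of $y'$ with $g\lq{k+2}{r+4}g'$. It contains $\Tg$, so it is nonempty and
belongs to $G'$. Lemma~\ref{lem:cert}(2) gives $p\in\eta^{-1}(P)$,
$p'\in\eta^{-1}(P')$ and an item $\Tg z$ of $g$, with $p\lq{k+2}r p'$ and
$p\lq kr z$.

Fix $c$, and apply the Piece Lemma to $y_{c-1}$ and $w_c$, with
$D=H\cup\{\lk,\#,\$\}$. We get a piece $z'$ of $w_c$ with $\Tg z\lq kr z'$,
hence $z\lq kr z'$. It contains $\Box$, so it is an item and belongs to $Z_c$.
By Lemma~\ref{lem:inherit}, $z\in Z_c$.

This holds for every $c$, so the content of $z$ is a history, and
$\eta(z)\in L_m(\As)$. By Fact~\ref{fct:basic}(4),
$(\eta(p),\eta(p'),\eta(z))$ is a solution of rank $r$ of $(P,P',L_m(\As))$.
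This proves~\eqref{eq:fork} and Proposition~\ref{prop:compress}.\qed

\section{Lower Bounds for Separation}\label{sec:sep}

Since compression leaves $k$ unchanged, it can be iterated.

\begin{proposition}\label{prop:tower}
Given $k\ge3$ and $h$ in unary, NFAs for $P,P'$ and a tape automaton $\As$, one
can compute in doubly exponential time two NFAs, over an alphabet with levels
at most $k+1$, whose languages are not $\Sigma_{k+2}$-separable exactly when
$(P,P',L_{\tow(h)}(\As))$ is solvable.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:compress} $h$ times. The last tape automaton has
one cell, so it is an NFA up to a polynomial translation. Conclude with
Lemma~\ref{lem:cert}.
\end{proof}

For item $a)$ of Theorem~\ref{thm:main}, take $k=n-2$ and $P=P'=A^*$. The fork
is then solvable if and only if $L_{\tow(h)}(\As)\ne\emptyset$. With $\As$
simulating $M$ and counting its steps, this expresses $\mathrm{Acc}(1,M,h)$.
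After flattening, we conclude that $\Sigma_n$-separation is \Tower-hard.

For item $b)$, we feed the construction with its own output. The next lemma
turns a separation instance into a fork in which only the third language is
large.

\begin{lemma}\label{lem:tofork}
Let $L_1,L_2$ be regular languages over a flat alphabet $B$, let $n\ge2$ and
$k=n+1$. Add letters $\#$ of level $1$ and $\Tg$ of level $k$. Let $P$ be the
set of words whose $\{\#\}$-pieces all contain $\Tg$, and let $P'$ be the set
of all words. Let $L$ be the set of words whose $\{\#\}$-pieces all lie in
$L_1\cup\Tg L_2$, at least one of them in $L_1$. Then $(P,P',L)$ is solvable if
and only if $L_1$ is not $\Sigma_n$-separable from $L_2$.
\end{lemma}

\begin{proof}
If $u\in L_1$, $v\in L_2$ and $u\lq nr v$, then for $N=2^r$, pumping gives
\[(\Tg v\#)^N\Tg v\ \lq kr\ (\Tg v\#)^N\,u\#\,(\Tg v\#)^N\Tg v,\]
and we may take $p'=p$. Conversely, let $p\lq k{r+2}w$ with $p\in P$ and
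$w\in L$. Take a piece $u\in L_1$ of $w$. By the Piece Lemma, used in both
directions, $u\lq nr x\lq kr x'$ for pieces $x$ of $p$ and $x'$ of $w$. Since
$x$ contains $\Tg$, we have $x'=\Tg v$ with $v\in L_2$. Hence $u\lq nr v$.
\end{proof}

We now describe a procedure $\mathrm{Red}(t,M,h)$. It outputs two NFAs over a
fixed flat alphabet of $4t+2$ letters, whose languages are not
$\Sigma_{4t+2}$-separable exactly when $\mathrm{Acc}(t,M,h)$ holds. For $t=0$,
it simulates $M$ for $h$ steps and outputs a trivial instance.

For $t\ge1$, let $x=t+|M|+h$, and let $C$ be a constant to be chosen.
\begin{enumerate}
\item Write down, \emph{without running it}, the following tape automaton
$\As$. It computes $\tow(h)$ and runs $\mathrm{Red}(t-1,M,\tow(h))$, which
leaves NFAs for two languages $L_1,L_2$ on its tape. It then uses them to
recognize the language $L$ of Lemma~\ref{lem:tofork}, for $n=4t-2$. By the
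recursion theorem, $\mathrm{Red}$ may use its own code here.
\item Apply Proposition~\ref{prop:tower}, with $k=4t-1$, to the fork
$(P,P',L_{\tow(x+C)}(\As))$, where $P$ and $P'$ are as in
Lemma~\ref{lem:tofork}.
\item Shift and flatten. The result is an instance for $\Sigma_{4t+2}$ with at
most $4t+2$ letters.
\end{enumerate}
The description of $\As$ has size polynomial in $x$. So the running time of
$\mathrm{Red}$ is triply exponential in $O(x+C)$, uniformly in $t$. Apply this
bound to the call $\mathrm{Red}(t-1,M,\tow(h))$: if $C$ is large enough, $\As$
never needs more than $\tow(x+C)$ cells. Since $\mathrm{Acc}(t-1,M,\tow(h))$
and $\mathrm{Acc}(t,M,h)$ are the same statement, the procedure is correct by
induction on $t$. This proves item $b)$ for separation.

\section{Lower Bounds for Membership}\label{sec:memb}

Membership for $\Sigma_{n+1}$ reduces to separation for
$\Sigma_n$~\cite{pzqalt}. We need a reduction in the other direction. With the
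results of Section~\ref{sec:sep}, it gives the statements on membership in
items $a)$ and $b)$ of Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:memb}
Given $n\ge2$ and NFAs for $L_1,L_2$ over a flat alphabet, one can compute in
elementary time a deterministic automaton for a language $L$ over a flat
alphabet, with the following property. If $L_1$ is $\Sigma_n$-separable from
$L_2$, then $L\in\Sigma_{n+1}$. Otherwise, $L\notin\BS_{n+1}$.
\end{proposition}

\begin{proof}
By flattening, it suffices to build $L$ over a stratified alphabet. Take
disjoint copies $\As_+$ and $\As_-$ of the NFA for $L_1$, and a copy $\As_0$ of
the NFA for $L_2$. To the input alphabet $B$, add a letter $\#$ of level $1$,
and all states of these three NFAs as letters of level $n$. The \emph{label} of
a position of level $1$ is the next letter, if that letter is a state. (Runs
are hidden in a similar way in~\cite{pzcomp}.) A \emph{segment} extends from a
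$\#$ up to the next $\#$, excluded, or to the end of the word.

A word is \emph{correct} if every position of level $1$ lies in a segment and
has a label, and if the labels of each segment form an accepting run, of one of
the three NFAs, on its letters from $B$. A segment then has a \emph{sign} $+$,
$-$ or $0$. Let $L$ consist of the incorrect words, together with the correct
words in which some segment of sign $+$ is followed only by segments of
sign $0$.

Suppose that $K\in\Sigma_n$ separates $L_1$ from $L_2$. Incorrectness is
witnessed by a few positions and by the absence of certain letters between
them, so it is a $\Sigma_{n+1}$ property. So is having a given label. In a
correct word, a segment has nonzero sign exactly when its letters from $B$ form
a word of $K$. As $n\geq2$, the existence of such a segment after a given
position is a $\Sigma_n$ property. Hence $L\in\Sigma_{n+1}$.

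Otherwise, fix $r$, set $N=2^r$, and take $u\in L_1$ and $v\in L_2$ with
$u\lq nr v$. Let $F$ be the $N$-th power of a word listing all states. By
Fact~\ref{fct:basic}(3) and pumping, $qF\eqv nr F$ for every state $q$. Choose
accepting runs of $\As_+$ and $\As_-$ on $u$, and of $\As_0$ on $v$. In $\#u$
and $\#v$, insert after each letter the current state and then $F$. This gives
segments $x_+,x_-,x_0$. Up to $\eqv nr$, they are the images of $\#u$, $\#u$
and $\#v$ under the morphism $a\mapsto aF$. By the Padding Lemma with $f$
empty, $x_\pm\lq nr x_0$.

Set $e=x_0^N$ and $g=ex_-ex_+e$. By pumping, $e\lq{n+1}r ex_\pm e$. Since $g$
ends with $e$,
\[g^N\ \lq{n+1}r\ g^Nx_-e\ \lq{n+1}r\ g^Nx_-ex_+e\ \eqv{n+1}r\ g^{N+1}\
\eqv{n+1}r\ g^N.\]
Thus $g^N\in L$ and $g^Nx_-e\notin L$ are $\eqv{n+1}r$-equivalent. As $r$ is
arbitrary, $L\notin\BS_{n+1}$.
\end{proof}

\noindent{\bf Dot-Depth.}
Add a neutral letter to the language $L$ above. This does not change its
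syntactic monoid, and it preserves definability in $\Sigma_{n+1}$. By
Straubing's theorem~\cite{straubing}, dot-depth $n+1$ corresponds to the
semigroup variety $\mathbf V*\mathbf{LI}$, where $\mathbf V$ is the monoid
variety of $\BS_{n+1}$. A monoid in $\mathbf V*\mathbf{LI}$ belongs to
$\mathbf V$. Hence the dichotomy of Proposition~\ref{prop:memb} persists in the
dot-depth hierarchy.

\smallskip\noindent{\bf Infinite Words.}
Replace each language $K$ by $K\bot^\infty$, for a new letter $\bot$. If
$K\in\Sigma_n$ with $n\ge2$, then $K\bot^\infty$ is $\Sigma_n$-definable: guess
the first $\bot$ and relativize. Conversely, appending $\bot^\infty$ preserves
the logical preorders, by the Composition Lemma of~\cite{ppz}. So positive
instances remain positive and negative instances remain negative. This
completes the proof of the lower bounds in Theorem~\ref{thm:main}.

\section{A Separation Algorithm for $\Sigma_n$}\label{sec:algo}

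We turn to item $c)$ of Theorem~\ref{thm:main}. In this section, the alphabet
is flat. We extend regular expressions with one operator that refers to
$\lq kr$, and show how to replace $k$ by $k-1$ at the price of one tower of
exponentials.

\subsection{Graded Languages and Expressions}

A \emph{graded language} is a decreasing sequence $X=(X_r)_{r\ge2}$ of
languages. It is \emph{void} if some $X_r$ is empty. Ordinary languages are
constant sequences. Union, intersection, concatenation, $X^*$ and $X^+$ are
taken rank by rank. We also set
\begin{gather*}
(\dn_kX)_r=\{y\mid y\lq kr x\text{ for some }x\in X_r\},\qquad
(\up_kX)_r=\{y\mid x\lq kr y\text{ for some }x\in X_r\},\\
(X^\sharp)_r=(X_r)^r(X_r)^*,\qquad
\langle Y,X\rangle_k=Y^*\,(Y^+\cap\up_kX)^\sharp\,Y^*.
\end{gather*}
Note that $\langle Y,Y\rangle_k=Y^\sharp$. Note also that $L_1$ is
$\Sigma_n$-separable from $L_2$ if and only if $L_1\cap\dn_nL_2$ is void.

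We compare graded languages up to a change of rank, in the manner of regular
cost functions~\cite{colcombet}. Write $X\sqsubseteq Y$ if for every $r$ there
is $r'$ with $X_{r'}\subseteq Y_r$. Write $X\sqsubseteq_kY$ if for every $r$
there is $r'$ such that each word of $X_{r'}$ is $\eqv kr$-equivalent to a word
of $Y_r$. Let $\equiv_k$ be the equivalence associated with $\sqsubseteq_k$. It
preserves voidness.

A \emph{$k$-expression} is built from $\emptyset$, $\varepsilon$ and letters by
union, concatenation, star and $\langle\cdot,\cdot\rangle_k$. Its \emph{depth}
is the nesting depth of the last operator. All four operators respect
$\equiv_k$, because $\eqv kr$ is a congruence.

\begin{proposition}\label{prop:elim}
Let $k\ge2$, and let $E,E'$ be $k$-expressions of total size $s$. In time
$\tow(2^{O(s)})$, one can compute a $(k-1)$-expression that is
$\equiv_{k-1}$-equivalent to $E$, and another that is $\equiv_{k-1}$-equivalent
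to $E\cap\dn_kE'$.
\end{proposition}

Let us deduce the algorithm. For $n=1$, it suffices to test whether a word of
$L_1$ is a scattered subword of a word of $L_2$. For $n\ge2$, convert the NFAs
to regular expressions, start from $L_1\cap\dn_nL_2$, and apply the proposition
$n-1$ times. We are left with testing whether a $1$-expression is void.

For this, compute for each subexpression $E$ the set $\mathrm{Alph}(E)$ of the
alphabets of the words of $E_r$, which is constant for large $r$. This is
immediate for the regular operators. The set
$\mathrm{Alph}(\langle Y,X\rangle_1)$ consists of the members of
$\mathrm{Alph}(Y^+)$ that contain a member of $\mathrm{Alph}(X)$. Indeed,
$x\lq1r y$ forces every letter of $x$ to occur in $y$. Conversely, if they all
occur in $y$, then $x$ is a scattered subword of a power of $y$. The total time
is at most $\tow^{(2n)}(s+O(1))$.

The rest of the section proves Proposition~\ref{prop:elim}. We fix $k\ge2$.

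\subsection{Systems}

A \emph{system} $S$ consists of a finite set $Q$ of states and of graded
languages $S_{bd}$, for $b,d\in Q$, called its \emph{members}. We require two
properties.
\begin{itemize}
\item[--] \emph{Product:} $(S_{bc})_r(S_{cd})_r\subseteq(S_{bd})_r$.
\item[--] \emph{Splitting:} for every $r$ there is $r'$ such that, whenever
$uv\in(S_{bd})_{r'}$, some state $c$ satisfies $u\in(S_{bc})_r$ and
$v\in(S_{cd})_r$.
\end{itemize}
If $S$ is a system, the graded languages $\dn_kS_{bd}$ also form a system, by
Fact~\ref{fct:basic}(1) and~(5). The intersections of the members of two
systems form a system on the product of the sets of states. For a relation
$\tau\subseteq Q^2$, we write
\[\dn\tau=\bigcap_{(b,d)\in\tau}\dn_kS_{bd}.\]
At each rank, $(\dn\tau)(\dn\tau')$ is contained in $\dn(\tau\tau')$.

We consider finite automata $\Gs$ whose transitions are labeled by graded
languages. We write $\Gs_{pq}$ for the graded language read along the nonempty
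paths from $p$ to $q$. The usual construction with $\varepsilon$-transitions
turns a $k$-expression $E$ into such an automaton, of size $2^{O(|E|)}$, in
which we put an $\varepsilon$-loop on each state. A subexpression
$\langle Y,X\rangle_k$ contributes a \emph{special transition}, labeled
$(Y^+\cap\up_kX)^\sharp$. Its source and its target each carry, as a loop, a
separate copy of the automaton of $Y$. We denote by $E_{pq}$ the resulting
graded languages. One of them is $E$.

\begin{lemma}\label{lem:system}
The graded languages $E_{pq}$ form a system.
\end{lemma}

\begin{proof}
Only splitting needs a proof, and only when the splitting point lies inside a
word $g_1\cdots g_j$ read by a special transition at some rank $\rho$. Here
$j\geq\rho$ and $g_i\in(Y^+\cap\up_kX)_\rho$. On one side of the point, there
are at least $(\rho-1)/2$ whole factors $g_i$. Read these with the special
transition, at rank $\lfloor(\rho-1)/2\rfloor$. Read the other factors with the
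loop on the other side. The point now lies on a path in a copy of the automaton
of $Y$, whose depth is smaller. So a bounded number of such steps suffices.
\end{proof}

\subsection{Eliminating One Downward Closure}

Fix an automaton $\Gs$ and a system $S$ with states $Q$. We show how to push a
constraint $\dn\tau$ from the paths of $\Gs$ to its transitions.

\begin{lemma}\label{lem:key}
For all $p,q,\tau$, one can compute in elementary time a $(k-1)$-expression
that is $\equiv_{k-1}$-equivalent to $\Gs_{pq}\cap\dn\tau$, if the following
are allowed as constants: the members of $S$, and the graded languages
$Z\cap\dn\tau'$, where $Z$ labels a transition of $\Gs$ and
$\tau'\subseteq Q^2$.
\end{lemma}

Let $M$ be the finite semigroup made of a zero and of the triples $(p,\tau,q)$.
Its product is $(p,\tau,q)(q,\tau',q')=(p,\tau\tau',q')$, and is zero when the
states do not match. For each nonzero $m\in M$, let $K_m$ be the union of all
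nonempty concatenations of \emph{generators} whose \emph{values} multiply to
$m$. There are two kinds of generators.
\begin{itemize}
\item[--] For a transition from $p$ to $q$ labeled $Z$, and for
$\tau\subseteq Q^2$, the \emph{leaf} $Z\cap\dn\tau$ has value $(p,\tau,q)$.
\item[--] Let $e=(p,\tau,p)$ be idempotent, let $b,d\in Q$, and set
$\tau'=\tau\cup\tau\{(b,d)\}\tau$. If $\tau'\ne\tau$, the \emph{jump}
$\langle K_e,S_{bd}\rangle_{k-1}$ has value $e'=(p,\tau',p)$.
\end{itemize}

This recursion is well founded, by an argument familiar from limitedness
problems~\cite{kirsten}. For a jump, $e'=ee'e$. If $e'$ were $\Js$-equivalent
to $e$, it would lie in the maximal subgroup at $e$, so that $(\tau')^j=\tau$
for some $j\ge2$. Then $\tau'=\tau'\tau^{j-1}\subseteq(\tau')^j=\tau$, a
contradiction. So $K_m$ refers to $K_e$ only when $m<_\Js e$. It follows that
each $K_m$ is given by an expression of the required form, of elementary size.
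We prove that
\begin{equation}\label{eq:key}
\Gs_{pq}\cap\dn\tau\ \equiv_{k-1}\ \bigcup_{\tau'\supseteq\tau}K_{(p,\tau',q)} .
\end{equation}

\smallskip\noindent{\bf Correctness.}
We show that $K_{(p,\tau,q)}\sqsubseteq\Gs_{pq}\cap\dn\tau$, by induction along
the recursion. It suffices to prove the corresponding statement for each
generator, and it is clear for leaves.

Consider a jump as above. Fix $r$, and let $C=(\Gs_{pp}\cap\dn\tau)_r$, which
is closed under concatenation. By induction, a word $y$ of the jump, at a large
enough rank, is a product of words of $C$. Moreover, as many consecutive
factors $g_i$ of this product as we wish satisfy $x_i\lq{k-1}r g_i$ for some
$x_i\in(S_{bd})_r$. In particular, $y\in C$.

By Ramsey's theorem, some product $f=g_ig_{i+1}\cdots g_j$ has an idempotent
$\eqv kr$-class. Write $f=g_if'$. Then $x_if'\lq{k-1}r f$, so pumping gives
$f\lq kr f^Nx_if'f^N$ for $N=2^r$. Hence $y\lq kr y'x_iy''$ with $y',y''\in C$.
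If $(b',b)$ and $(d,d')$ are in $\tau$, then $y'$ lies below a word of
$(S_{b'b})_r$ and $y''$ lies below a word of $(S_{dd'})_r$. Thus $y$ lies below
a word of $(S_{b'd'})_r$. This shows that $y\in(\dn\tau')_r$.

\smallskip\noindent{\bf Completeness.}
This part adapts the factorization argument of Place and
Zeitoun~\cite{pzqalt}. Fix $r$. The \emph{class} of a word means its
$\eqv{k-1}r$-class. Let
\[T^\rho(y)=\{(b,d)\in Q^2\mid y\in(\dn_kS_{bd})_\rho\}.\]
This relation decreases as $\rho$ grows. By splitting, for every $\rho$ there
is $\rho'$ such that $T^{\rho'}(yy')\subseteq T^\rho(y)T^\rho(y')$ for all
$y,y'$.

A \emph{run} is a nonempty path of $\Gs$, together with a word of $Z_r$ for
each transition labeled $Z$ along it. We write a run as the word $y$ that it
reads. A run from $p$ to $q$ is \emph{$\rho$-good, with value $(p,\tau,q)$}, if
$T^\rho(y)\subseteq\tau$ and $(K_{(p,\tau,q)})_r$ contains a word of the same
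class as $y$. To finish proving~\eqref{eq:key}, it suffices to find one $\rho$
for which every run is $\rho$-good. We use three rules, in which $\rho\ge r$,
and $\rho'$ is independent of the runs.
\begin{enumerate}[label=(\Alph*)]
\item A run $y$ with one transition is $r$-good. Use the leaf for
$\tau=T^r(y)$.
\item The concatenation of two $\rho$-good runs is $\rho'$-good, with the
product of their values.
\item Let $f,z,f'$ be runs from $p$ to $p$ with the same idempotent class.
Assume that $f$ and $f'$ are $\rho$-good, with the same idempotent value
$e=(p,\tau,p)$. Then $fzf'$ is $\rho'$-good.
\end{enumerate}
Only (C) needs a proof. Choose $g\in(K_e)_r$ in the common class. If
$(b,d)\in T^r(z)$, then $z\lq kr x$ for some $x\in(S_{bd})_r$, and so
$x\lq{k-1}r z\eqv{k-1}r g$. Therefore $g^r$ belongs to
$\langle K_e,S_{bd}\rangle_{k-1}$ at rank $r$. Multiply $g$ by one copy of
$g^r$ for each such pair $(b,d)$ that defines a jump. The result has the same
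class as $fzf'$. It lies in $(K_{(p,\sigma,p)})_r$, where $\sigma$ is the
product of $\tau$ and of the relations of these jumps. Each of these relations
contains $\tau$ and is unchanged by multiplication with $\tau$. Hence $\sigma$
contains $\tau\,T^r(z)\,\tau$, which contains $T^{\rho'}(fzf')$ for a
suitable $\rho'$.

Now map each run to the triple made of its source, its class and its target.
These triples, with a zero, form a finite semigroup. Simon's
theorem~\cite{simon90} states that every sequence of elements of a finite
semigroup has a factorization tree whose height is bounded in terms of the
semigroup alone, and in which the children of a node with more than two
children all have the same idempotent product. We argue by induction on the
height. Rules (A) and (B) handle leaves and binary nodes.

Consider a node whose children are loops at $p$ with the same idempotent class.
They are good by induction, and we fix a value for each. Choose $\ell$ such
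that any $\ell$ elements of $M$ have an infix with idempotent product. Call an
infix of at most $\ell$ children \emph{short}. Short infixes are good by (B).
We use a second induction, on the number of idempotents that are values of
short infixes.

If there are fewer than $\ell$ children, use (B). Otherwise, take a short infix
$f$ with idempotent value $e$ among the first $\ell$ children. Let $f'$ be a
short infix with value $e$ that ends as late as possible. If some child lies
strictly between $f$ and $f'$, the prefix ending with $f'$ is good by (C)
and (B). If not, this prefix has at most $2\ell$ children, and it is good
by (B). The remaining suffix has no short infix with value $e$, so the second
induction applies to it.

The rules are nested to a depth that does not depend on the run. This proves
completeness, and Lemma~\ref{lem:key}.\qed

\medskip
We also need to push $\dn\tau$ through the operator $\sharp$.

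\begin{lemma}\label{lem:sharp}
For every graded language $Z$,
\[Z^\sharp\cap\dn\tau\ \equiv_{k-1}\
\bigcup\,(Z^+\cap\dn\tau_1)(Z^+\cap\dn\tau_2)^\sharp(Z^+\cap\dn\tau_3),\]
where the union ranges over the triples with $\tau_2$ idempotent and
$\tau\subseteq\tau_1\tau_2\tau_3$.
\end{lemma}

\begin{proof}
The right side is contained in the left side at each rank. Conversely, fix $r$,
and then a large $j$. At a large enough rank, a word of the left side has the
form $z_0z_1\cdots z_{j+1}$, with $z_i\in(Z^+)_r$ and, by splitting,
$\tau\subseteq T^r(z_0)\cdots T^r(z_{j+1})$. By Ramsey's theorem,
$z_1,\dots,z_j$ has an infix $f$ whose $\eqv{k-1}r$-class and whose product of
relations are both idempotent. Replacing $f$ by $f^r$ gives an equivalent word
of the right side, at rank $r$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:elim}}

A \emph{stack} is a finite list of $k$-expressions. We attach a system $S[\pi]$
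to each stack $\pi$. For the empty stack, it has no states. Suppose that
$S[\pi]$ has states $Q$. A state of $S[E,\pi]$ is a state of the automaton of
$E$, together with a list of at most $|Q|^2$ states of $Q$. The member from
$(p;b_1,\dots,b_i)$ to $(q;d_1,\dots,d_i)$ is
\[E_{pq}\cap\dn\tau,\qquad\text{where }\tau=\{(b_1,d_1),\dots,(b_i,d_i)\}\]
and $\dn\tau$ refers to $S[\pi]$. Members between lists of different lengths
are empty. This is a system, by Lemma~\ref{lem:system} and the closure
properties above. The two graded languages in the proposition are members of
$S[E]$ and of $S[E,E']$.

We recursively translate each member $E_{pq}\cap\dn\tau$ of $S[E,\pi]$ into an
$\equiv_{k-1}$-equivalent $(k-1)$-expression. By Lemma~\ref{lem:key}, it
suffices to translate the members of $S[\pi]$, which we do recursively, and the
leaves $Z\cap\dn\tau'$. There are two kinds of leaves.

\smallskip\noindent{\bf Ordinary Transitions.}
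Here $Z=\{w\}$, with $w\in A\cup\{\varepsilon\}$. For $k,r\ge2$, the word $w$
is comparable for $\lq kr$ only with itself. So $w$ belongs to $\dn_kX$, or to
$\up_kX$, exactly when it belongs to $X$. It belongs to $X^\sharp$ exactly when
both $w$ and $\varepsilon$ belong to $X$. By structural recursion, we can thus
decide whether $w$ belongs to $\dn\tau'$, and the answer does not depend on the
rank. The leaf is $\{w\}$ or $\emptyset$.

\smallskip\noindent{\bf Special Transitions.}
Here $Z=R^\sharp$, with $R=Y^+\cap\up_kX$. By Lemma~\ref{lem:sharp}, it
suffices to translate the graded languages $R^+\cap\dn\tau''$. Apply
Lemma~\ref{lem:key} to the automaton with a single loop labeled $R$. We are
left with members of $S[\pi]$, and with graded languages $R\cap\dn\sigma$. Now
$x\lq kr y$ implies $x\eqv{k-1}r y$. Up to $\equiv_{k-1}$, we may therefore
keep the lower word instead of the upper one:
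\[Y^+\cap\up_kX\cap\dn\sigma\ \equiv_{k-1}\ X\cap\dn_k(Y^+\cap\dn\sigma).\]
The right side is a member of $S[X,Y^+,\pi]$, which we translate recursively.

\smallskip\noindent{\bf Termination and Cost.}
Give a stack the weight $\sum3^{\mathrm{depth}(E)}$, summed over its entries. A
recursive call either removes the first entry, or replaces it by two entries of
smaller depth. Both operations decrease the weight. So the depth of the
recursion and the lengths of the stacks are $2^{O(s)}$.

Every entry is a subexpression $Y$ of the input, or is of the form $Y^+$.
Adding one to a stack turns $N$ states into at most $2^{O(s)}(N+1)^{N^2}$
states. Hence all systems have at most $\tow(2^{O(s)})$ states. The work done
by one call, and the number of calls it makes, are elementary in this bound.
The total time is thus $\tow(2^{O(s)})$. This proves
Proposition~\ref{prop:elim}, and completes the proof of
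Theorem~\ref{thm:main}.\qed

\section{Conclusion}

Separation is non-elementary from $\Sigma_5$ on, and membership from $\Sigma_6$
and $\BS_6$ on, over finite and infinite words. Over finite words, deciding
$\Sigma_n$ needs about $n/4$ iterations of the tower function, and $2n$
iterations are enough. Both bounds have the same source. A comparison at level
$k+2$ can enforce arbitrarily many nested comparisons at level $k$, and each of
them costs an exponential.

Two questions remain. First, we do not know whether $\Sigma_4$-separation is
elementary: Place's algorithm~\cite{place} stops at $\Sigma_3$, and our lower
bound starts at $\Sigma_5$. Second, we have no upper bound for $\BS_n$. Since
$\Sigma_n\subseteq\BS_n\subseteq\Sigma_{n+1}$, our algorithm locates a language
among the levels $\BS_n$ up to an error of one. Whether the exact level can be
found in $\Ff$ is left open.

\end{document}
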